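\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Orb}{\mathcal{O}_{\lambda}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Gromov width of $SO(m)$ orbits via Gram--Schmidt]
{Gromov width of special orthogonal coadjoint orbits via the Gram--Schmidt process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pabiniak proved that a regular coadjoint orbit $\Orb$ of the special orthogonal
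group has Gromov width at least $r=\min|\langle\alpha^\vee,\lambda\rangle|$, where
$\alpha^\vee$ runs over the coroots. We give a short, self-contained proof. The
Gram--Schmidt process provides a chart $\C^N\to\Orb$ in which the symplectic form
has a potential growing at least like $r\log|z|^2$, and Moser's method turns this
inequality into an embedded ball. With highest weight vectors in place of Gram
determinants, the argument applies to all coadjoint orbits of compact connected
Lie groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gromov's nonsqueezing theorem \cite{G} shows that volume is not the only
obstruction to embedding a ball into a symplectic manifold. Let
$$B^{2N}_a=\{z\in\C^N \mid \pi|z|^2<a\}$$
be the ball of capacity $a$, with the form $\omega_{std}=\sum dx_j\wedge dy_j$.
For a symplectic manifold of dimension $2N$, the supremum of the capacities of
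the balls that embed into it symplectically is called its \textbf{Gromov width}.

Let $G=SO(m)$, where $m\geq 3$ and $m=2n$ or $m=2n+1$. By means of the pairing
$(A,B)=-\frac12\operatorname{trace}(AB)$ we regard both $\lie g$ and $\lie g^*$
as the space of real skew symmetric matrices. Each coadjoint orbit has the form
$\Orb=\{g\lambda g^{-1}\mid g\in G\}$ with
$$\lambda=\diag\big(L(\lambda_1),\ldots,L(\lambda_n),0\big),\qquad
L(a)=\begin{pmatrix}0&-a\\ a&0\end{pmatrix},$$
where the last entry $0$ is omitted if $m$ is even. The orbit is
\textbf{regular} if $\lambda$ can be chosen with
$$\lambda_1>\dots>\lambda_n>0\quad(m\text{ odd}),\qquad
\lambda_1>\dots>\lambda_{n-1}>|\lambda_n|\quad(m\text{ even}).$$
It then has dimension $2N$, with $N=n^2$ and $N=n(n-1)$ respectively. The
Kostant--Kirillov form $\omega$ on $\Orb$ is characterized by its pullback under
$g\mapsto g\lambda g^{-1}$, which is
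\begin{equation}\label{kks}
\frac1{2\pi}\,d\,(\lambda,g^{-1}dg).
\end{equation}
The factor $1/2\pi$ corresponds to the convention $S^1=\R/\Z$ of \cite{P1}; for
$m=3$ it gives the sphere $\Orb$ the area $2\lambda_1$. The sign of $\omega$ does
not affect the width, since $z\mapsto\bar z$ reverses $\omega_{std}$.

Our aim is a simple proof of the main theorem of \cite{P1}.

\begin{theorem}[Pabiniak]\label{main}
Every regular coadjoint orbit $\Orb$ of $SO(m)$ has Gromov width at least
$$r=\min\{\,|\langle\alpha^\vee,\lambda\rangle|\;;\ \alpha^\vee\text{ a coroot}\}.$$
\end{theorem}

In Section \ref{general} we extend the proof to all orbits of all compact
connected groups, the minimum being taken over the nonzero pairings. Caviedes
Castro \cite[Main Theorem]{CC} showed that for compact connected simple groups
the same number bounds the width from above. The two bounds together give the
formula known as the Karshon--Tolman conjecture.

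\begin{corollary}
If $G$ is a compact connected simple Lie group and $\lambda\neq0$, then the
Gromov width of $\Orb$ equals
$\min\{|\langle\alpha^\vee,\lambda\rangle|\,;\,
\langle\alpha^\vee,\lambda\rangle\neq0\}$.
\end{corollary}

The earlier proofs of the lower bound construct a torus action of half the
dimension on part of the orbit and find a simplex in its momentum image.
Pabiniak \cite{P1,P2} uses the Gelfand--Tsetlin system. For Theorem \ref{main}
she determines its polytope by solving two inverse eigenvalue problems, computes
the isotropy weights at a vertex, and applies a theorem of Karshon and Tolman
\cite{KT}. Fang, Littelmann and Pabiniak \cite{FLP} treat all simple groups, for
$\lambda$ on a rational line, by toric degenerations and Newton--Okounkov bodies.
Alekseev, Hoffman, Lane and Li \cite{AHLL} treat all regular orbits by
Poisson--Lie theory and tropicalization. Hoffman and Lane \cite{HL} reduce the
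remaining cases to an algebraic conjecture.

We use no torus action and no polytope. We write down a chart in which
$\omega=dd^c\varphi$, where $\varphi$ is a combination of logarithms of Gram
determinants. A few triangular minors show that
$\varphi\geq r\log(1+|z|^2)-C$. This inequality produces the ball, because the
relevant Moser flow moves downhill for a proper function and so cannot escape to
infinity.

Several of the ideas have a history. The potential $\varphi$ is classical; see
\cite{BFR,AKQ}. The principle that growth of a potential yields balls underlies
the bound of the Gromov width by Seshadri constants, due to McDuff and
Polterovich \cite{MP} (see \cite[Theorem 5.1.22]{L}), which offers another route
for rational $\lambda$. The closest work in this direction is that of Witt
Nystr\"om \cite[Theorems B and D]{WN}. He compares potentials by the same growth
condition as in our Lemma \ref{moser}, for ample line bundles on projective
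manifolds, and glues them by a regularized maximum. Moser's method \cite{Mo} was
applied to pairs of plurisubharmonic functions by Eliashberg and Gromov
\cite{EG}. What we add is that on the orbit the growth can be read off directly,
for all real $\lambda$, and that no line bundle, blow-up or gluing is then
needed. The proof of Theorem \ref{main} quotes none of these results.

\textbf{Organization.} Section \ref{prelim} gives the criterion for embedding a
ball. We construct the chart in Section \ref{chart} and estimate its potential in
Section \ref{potential}. Theorem \ref{main} follows in Section \ref{mainproof}.
Section \ref{general}, which is not needed for Theorem \ref{main}, treats
non-regular orbits and other groups.

\section{Preliminaries}\label{prelim}

\subsection{Potentials and embeddings of balls}
Let $J$ be the complex structure of $\C^N$. For a smooth real function $\varphi$
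put
$$d^c\varphi=\frac1{2\pi}\im\partial\varphi=-\frac1{4\pi}\,d\varphi\circ J,
\qquad\text{so that}\qquad dd^c\varphi=\frac{i}{2\pi}\partial\bar\partial\varphi .$$
The function $\varphi$ is \textbf{plurisubharmonic} (psh) if
$dd^c\varphi(\xi,J\xi)\geq0$ for all tangent vectors $\xi$. It is
\textbf{strictly psh} if the inequality is strict for $\xi\neq 0$, and then
$dd^c\varphi$ is symplectic. We write $x^*y$ for Hermitian products.

\begin{lemma}\label{lognorm}
Let $w$ be a nowhere zero holomorphic map from $\C^N$ to a Hermitian vector
space, and let $q=w/|w|$. Then
\begin{enumerate}
\item $2\pi\, d^c\log|w|^2=\im q^*dq$;
\item $\log|w|^2$ is psh, and $(dd^c\log|w|^2)(\xi,J\xi)=0$ only if $dw(\xi)$ is
a multiple of $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\partial\log|w|^2=w^*dw/|w|^2=q^*dq+d\log|w|$, which gives (1).
Differentiating once more,
$$(dd^c\log|w|^2)(\xi,J\xi)=\frac{|w|^2|dw(\xi)|^2-|w^*dw(\xi)|^2}{\pi|w|^4},$$
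so (2) is the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{moser}
Let $\varphi_0,\varphi_1$ be strictly psh on $\C^N$, and suppose that
$\rho=\varphi_1-\varphi_0$ tends to $+\infty$ as $|z|\to\infty$. Then
$(\C^N,dd^c\varphi_0)$ embeds symplectically into $(\C^N,dd^c\varphi_1)$.
\end{lemma}

\begin{proof}
For $t\in[0,1]$ the function $\varphi_0+t\rho$ is strictly psh. Let
$\omega_t=dd^c(\varphi_0+t\rho)$ and define $X_t$ by
$\omega_t(X_t,\cdot)=-d^c\rho$. Evaluating this equation on $JX_t$ gives
$$d\rho(X_t)=-4\pi\,\omega_t(X_t,JX_t)\leq0 .$$
Thus every trajectory stays in a sublevel set of $\rho$, and these sets are
compact. Hence the flow $\psi_t$ of $X_t$ is defined on all of $\C^N$ for
$0\le t\le 1$, and each $\psi_t$ is a diffeomorphism onto an open set. By
Cartan's formula,
$\frac{d}{dt}\psi_t^*\omega_t=\psi_t^*(d\iota_{X_t}\omega_t+dd^c\rho)=0$.
Therefore $\psi_1^*\omega_1=\omega_0$.
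\end{proof}

\begin{proposition}\label{ball}
Let $\varphi$ be strictly psh on $\C^N$, and suppose that
$\varphi\geq r\log(1+|z|^2)-C$ for some constants $r>0$ and $C$. Then
$B_a^{2N}$ embeds symplectically into $(\C^N,dd^c\varphi)$ for every $0<a<r$.
\end{proposition}

\begin{proof}
Put $\ell=\log(1+|z|^2)$. The map
\begin{equation}\label{radial}
z\longmapsto\sqrt{\frac a\pi}\;\frac{z}{\sqrt{1+|z|^2}}
\end{equation}
is a diffeomorphism from $\C^N$ onto $B_a^{2N}$. It multiplies $z$ by a real
function, so it pulls back the primitive $\frac12\im z^*dz$ of $\omega_{std}$ to
$$\frac a{2\pi}\,\frac{\im z^*dz}{1+|z|^2}=a\,d^c\ell .$$
Hence $B^{2N}_a$ is symplectomorphic to $(\C^N,a\,dd^c\ell)$. By Lemma
\ref{lognorm} with $w=(1,z)$, the function $\ell$ is strictly psh. Since
$\varphi-a\ell\geq(r-a)\ell-C$ tends to $+\infty$, Lemma \ref{moser} applies.
\end{proof}

\begin{remark}\label{attained}
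The ball $B^{2N}_r$ itself also embeds. Replace $a\ell$ by $h(\ell)$, where
$h(\ell)=r\ell-r\log(2+\ell)$. As $h'>0$ and $h''>0$, the function $h(\ell)$ is
strictly psh, and $\varphi-h(\ell)\to+\infty$. Since $h'$ increases to $r$, the
map \eqref{radial} with $h'(\ell)$ in place of $a$ is a diffeomorphism onto
$B^{2N}_r$. It pulls back $\frac12\im z^*dz$ to $d^c(h(\ell))$.
\end{remark}

\subsection{Coroots of the special orthogonal group}
Let $\lambda$ be regular. If $m$ is even, conjugation by $\diag(1,\ldots,1,-1)$
changes the sign of $\lambda_n$ and is a symplectomorphism between the
corresponding orbits. It does not change $r$, so we assume from now on that
$\lambda_n\geq0$. Put
$$b_j=\lambda_j-\lambda_{j+1}>0\quad(j<n),\qquad b_n=\lambda_n\geq 0 .$$
The pairings of $\lambda$ with the coroots are $\pm\lambda_j\pm\lambda_k$ for
$j\neq k$, and also $\pm2\lambda_j$ if $m$ is odd. Therefore
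\begin{equation}\label{rvalue}
r=\begin{cases}
\min\{b_1,\ldots,b_{n-1},2b_n\}&\text{if }m=2n+1,\\
\min\{b_1,\ldots,b_{n-1}\}&\text{if }m=2n.
\end{cases}
\end{equation}

\section{The Gram--Schmidt chart}\label{chart}

Let $e_1,\ldots,e_m$ be the standard basis of $\C^m$, and let $x\cdot y=x^Ty$ be
the bilinear product, so that $x^*y=\bar x\cdot y$. For $1\le j\le n$ put
$$f_j=\frac{e_{2j-1}-ie_{2j}}{\sqrt2},\qquad
W_j=\operatorname{span}_\C(e_{2j+1},\ldots,e_m).$$
Then $f_j\cdot f_k=0$, $f_j^*f_k=\delta_{jk}$ and $\lambda f_j=i\lambda_jf_j$.
Note that $W_j\neq0$ unless $j=n$ and $m$ is even. Since $\sum_j(m-2j)=N$, we
may write points of $\C^N$ as $z=(z_1,\ldots,z_n)$ with $z_j\in W_j$.

We define vectors $v_1(z),\ldots,v_n(z)$ successively by
\begin{equation}\label{frame}
v_j=f_j+z_j-\tfrac12(z_j\cdot z_j)\bar f_j+\sum_{l<j}c_{jl}\bar f_l ,
\end{equation}
choosing the $c_{jl}$ so that
\begin{equation}\label{isotropic}
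v_j\cdot v_k=0\qquad\text{for all }k\le j .
\end{equation}
This can be done in exactly one way. Indeed, whatever the $c_{jl}$ are, we have
$v_j\cdot v_j=0$ and
\begin{equation}\label{triangular}
f_l^*v_j=0\quad(l<j),\qquad f_j^*v_j=1 .
\end{equation}
For $k<j$, the coefficient of $c_{jl}$ in $v_j\cdot v_k$ is $f_l^*v_k$. By
\eqref{triangular}, the equations \eqref{isotropic} with $k<j$ thus form a
triangular linear system for the $c_{jl}$, with ones on the diagonal. Its
solution is a polynomial in $z$. So the $v_j$ are holomorphic, and $v_j(0)=f_j$.

By \eqref{triangular} the $v_j$ are linearly independent. Let $q_1,\ldots,q_n$ be
obtained from them by the Hermitian Gram--Schmidt process. These vectors depend
smoothly on $z$, and they satisfy $q_j^*q_k=\delta_{jk}$ and, by
\eqref{isotropic}, $q_j\cdot q_k=0$. Equivalently, the real vectors
$$\sqrt2\re q_1,\ -\sqrt2\im q_1,\ \ldots,\ \sqrt2\re q_n,\ -\sqrt2\im q_n$$
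are orthonormal. Take them as the first $2n$ columns of an orthogonal matrix
$g(z)$. If $m$ is odd, choose the last column so that $\det g=1$. If $m$ is even,
then $\det g=1$ because $g(0)=I$ and $\C^N$ is connected. We obtain a smooth map
$g\colon\C^N\to SO(m)$ with $gf_j=q_j$. Our chart is
$$\Psi\colon\C^N\to\Orb,\qquad\Psi(z)=g(z)\,\lambda\,g(z)^{-1}.$$

\begin{lemma}\label{injective}
The map $\Psi$ is injective.
\end{lemma}

\begin{proof}
Fix $j$ with $W_j\neq0$. The Hermitian matrix $-i\Psi(z)$ has the eigenvalues
$\lambda_1,\ldots,\lambda_j$, with eigenvectors $q_1,\ldots,q_j$, and by
regularity all its other eigenvalues are smaller than $\lambda_j$. So $\Psi(z)$
determines
$\operatorname{span}(q_1,\ldots,q_j)=\operatorname{span}(v_1,\ldots,v_j)$.
The vector $v_j$ is the only element of this span satisfying
\eqref{triangular}, and $z_j$ is its orthogonal projection to $W_j$.
\end{proof}

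\section{The potential of the chart}\label{potential}

Give $\Lambda^j\C^m$ its usual Hermitian product and set
$$w_j=v_1\wedge\dots\wedge v_j,\qquad\varphi=\sum_{j=1}^nb_j\log|w_j|^2 .$$
Thus $|w_j|^2$ is the Gram determinant of $v_1,\ldots,v_j$.

\begin{lemma}\label{pullback}
$\Psi^*\omega=dd^c\varphi$.
\end{lemma}

\begin{proof}
We have $w_j/|w_j|=q_1\wedge\dots\wedge q_j$. Lemma \ref{lognorm}(1) and the
Leibniz rule give $2\pi\,d^c\log|w_j|^2=\sum_{k\leq j}\im q_k^*dq_k$. Since
$\sum_{j\geq k}b_j=\lambda_k$, it follows that
$$2\pi\,d^c\varphi=\sum_k\lambda_k\im q_k^*dq_k
=\sum_k\lambda_k\im f_k^*(g^{-1}dg)f_k .$$
For a real skew symmetric matrix $X$ we have $f_k^*Xf_k=iX_{2k,2k-1}$ and
$(\lambda,X)=\sum_k\lambda_kX_{2k,2k-1}$. Hence
$2\pi\,d^c\varphi=(\lambda,g^{-1}dg)$. Now apply $d$ and compare with
\eqref{kks}.
\end{proof}

\begin{lemma}\label{growth}
The function $\varphi$ is strictly psh, and
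$\varphi\geq r\log\big(1+\tfrac12|z|^2\big)$.
\end{lemma}

\begin{proof}
Expand $w_j$ in the orthonormal basis of $\Lambda^j\C^m$ induced by the basis
$$f_1,\ldots,f_j,\ \bar f_1,\ldots,\bar f_j,\ e_{2j+1},\ldots,e_m$$
of $\C^m$. Let $x$ be one of $f_j,\bar f_j,e_{2j+1},\ldots,e_m$. By
\eqref{triangular}, the coefficient of $f_1\wedge\dots\wedge f_{j-1}\wedge x$ is
the determinant of a triangular matrix with diagonal $1,\ldots,1,x^*v_j$. So by
\eqref{frame} the coordinates of $w_j$ include
\begin{equation}\label{coordinates}
1,\qquad-\tfrac12\,z_j\cdot z_j,\qquad\text{and all the coordinates of }z_j .
\end{equation}

By Lemma \ref{lognorm}(2), $\varphi$ is psh. Suppose that
$dd^c\varphi(\xi,J\xi)=0$ for some $\xi=(\xi_1,\ldots,\xi_n)$. If $W_j\neq0$,
then $b_j>0$, so $dw_j(\xi)$ is a multiple of $w_j$. One coordinate of $w_j$ is
the constant $1$, so $dw_j(\xi)=0$, and \eqref{coordinates} gives $\xi_j=0$.
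Hence $\xi=0$, and $\varphi$ is strictly psh.

Again by \eqref{coordinates}, $|w_j|^2\geq1+|z_j|^2+\frac14|z_j\cdot z_j|^2$. We
claim that
$$b_j\log|w_j|^2\geq r\log\big(1+\tfrac12|z_j|^2\big)\qquad(1\le j\le n).$$
For $j<n$ this holds because $b_j\geq r$, by \eqref{rvalue}. For $j=n$ and $m$
even, the right side is zero and the left side is nonnegative. For $j=n$ and $m$
odd, $W_n$ is the line $\C e_m$. Then $|z_n\cdot z_n|=|z_n|^2$, so
$|w_n|^2\geq(1+\frac12|z_n|^2)^2$, and $2b_n\geq r$. This proves the claim. Sum
over $j$ and use $\prod_j(1+\frac12|z_j|^2)\geq1+\frac12|z|^2$.
\end{proof}

\section{Proof of the main theorem}\label{mainproof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{pullback} and \ref{growth}, the form $\Psi^*\omega=dd^c\varphi$ is
nondegenerate. So $\Psi$ is an immersion between manifolds of the same dimension.
It is injective by Lemma \ref{injective}, hence a symplectic embedding of
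$(\C^N,dd^c\varphi)$ into $\Orb$. Lemma \ref{growth} gives
$\varphi\geq r\log(1+|z|^2)-r\log2$. By Proposition \ref{ball}, every ball of
capacity $a<r$ embeds symplectically into $\Orb$.
\end{proof}

\section{Non-regular orbits and other groups}\label{general}

In this section $G$ is any compact connected Lie group, $\lie t$ is the Lie
algebra of a maximal torus, and $\lambda\in\lie t^*\subset\lie g^*$. An element
$X\in\lie t$ acts on a vector of weight $\mu$ by $i\langle X,\mu\rangle$. The
form $\omega$ is defined by \eqref{kks}, with the natural pairing of $\lie g$ and
$\lie g^*$. We use highest weight theory, the Iwasawa decomposition and the
connectedness of coadjoint stabilizers; see \cite{Kn}. The choice of the weight
$\mu$ and of the vectors $F_\alpha v$ below parallels the construction of a
simplex in \cite{FLP}.

\begin{theorem}\label{allgroups}
Suppose that $\Orb$ is not a point, and let
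$$r=\min\{\,|\langle\alpha^\vee,\lambda\rangle|\;;\ \alpha^\vee\text{ a coroot},\
\langle\alpha^\vee,\lambda\rangle\neq0\}.$$
Then the open ball of capacity $r$ embeds symplectically into $\Orb$.
\end{theorem}

\begin{proof}
Passing to the universal cover of the semisimple part of $G$ changes neither $r$
nor the symplectic manifold. So let $G$ be simply connected and $\lambda$
dominant. Write $\lambda=\sum_{j\in S}b_j\varpi_j$, where the $\varpi_j$ are
distinct fundamental weights and $b_j>0$. Each $b_j$ is the pairing of $\lambda$
with a simple coroot, so $b_j\geq r$. Let $v_j$ be a unit highest weight vector
in the irreducible unitary representation with highest weight $\varpi_j$. Then
$v=\bigotimes_{j\in S}v_j$ is a highest weight vector of weight
$\mu=\sum_{j\in S}\varpi_j$.

Let $R$ be the set of roots with $\langle\alpha^\vee,\lambda\rangle>0$, or
equivalently with $\langle\alpha^\vee,\mu\rangle>0$, and let $N=|R|$. Then
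$\dim\Orb=2N$. For $\alpha\in R$, a nonzero root vector $F_\alpha$ of weight
$-\alpha$ does not annihilate $v$, and we scale it so that $|F_\alpha v|=1$. The
vectors $v$ and $F_\alpha v$ have distinct weights, so they are orthonormal. For
$x\in\C^N$ put
$$u=\exp\Big(\sum_{\alpha\in R}x_\alpha F_\alpha\Big)\in G_\C,\qquad
w_j=uv_j,\qquad w=uv=\bigotimes_{j\in S}w_j,\qquad z_\alpha=(F_\alpha v)^*w .$$
Comparing weights, we see that $v_j^*w_j=1$ and $v^*w=1$. We also see that
$z_\alpha-x_\alpha$ is a polynomial in those $x_\beta$ for which $\beta$ has
smaller height than $\alpha$. Hence $z=(z_\alpha)$ is a global holomorphic
coordinate system on $\C^N$, and the coordinates of $w$ in a suitable orthonormal
basis include $1$ and all the $z_\alpha$. As in Lemma \ref{growth}, $\log|w|^2$
is therefore strictly psh and at least $\log(1+|z|^2)$. Each $\log|w_j|^2$ is psh
and nonnegative. It follows that
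$$\varphi=\sum_{j\in S}b_j\log|w_j|^2
=r\log|w|^2+\sum_{j\in S}(b_j-r)\log|w_j|^2$$
is strictly psh and satisfies $\varphi\geq r\log(1+|z|^2)$.

By the Iwasawa decomposition, $u=gs$, where $g\in G$ depends smoothly on $z$ and
$s$ multiplies each highest weight vector by a positive number. Thus
$gv_j=w_j/|w_j|$. Since $\im v_j^*Xv_j=\langle X,\varpi_j\rangle$ for all
$X\in\lie g$, Lemma \ref{lognorm}(1) gives
$2\pi\,d^c\varphi=\langle g^{-1}dg,\lambda\rangle$. So the map
$\Psi(z)=\operatorname{Ad}^*_{g(z)}\lambda$ satisfies $\Psi^*\omega=dd^c\varphi$.

The stabilizer of $\lambda$ is connected. Its complexified Lie algebra is spanned
by $\lie t$ and the root spaces with $\langle\alpha^\vee,\lambda\rangle=0$. These
root spaces annihilate $v$, because $\langle\alpha^\vee,\mu\rangle=0$ as well. So
the stabilizer preserves the line $\C v$, and $\Psi(z)$ determines the line
$\C gv=\C w$. Since $v^*w=1$, it determines $w$, and hence $z$. Thus $\Psi$ is a
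symplectic embedding of $(\C^N,dd^c\varphi)$ into $\Orb$. Proposition \ref{ball}
and Remark \ref{attained} complete the proof.
\end{proof}

\begin{thebibliography}{AHLL}

\bibitem[AHLL]{AHLL} A. Alekseev, B. Hoffman, J. Lane and Y. Li,
\emph{Action-angle coordinates on coadjoint orbits and multiplicity free spaces
from partial tropicalization}, arXiv:2003.13621.

\bibitem[AKQ]{AKQ} H. Azad, R. Kobayashi and M. N. Qureshi,
\emph{Quasi-potentials and K\"ahler--Einstein metrics on flag manifolds},
J. Algebra \textbf{196} (1997), 620--629.

\bibitem[BFR]{BFR} M. Bordemann, M. Forger and H. R\"omer,
\emph{Homogeneous K\"ahler manifolds: paving the way towards new supersymmetric
sigma models}, Comm. Math. Phys. \textbf{102} (1986), 605--647.

\bibitem[CC]{CC} A. Caviedes Castro,
\emph{Upper bound for the Gromov width of coadjoint orbits of compact Lie groups},
J. Lie Theory \textbf{26} (2016); arXiv:1404.4647.

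\bibitem[EG]{EG} Y. Eliashberg and M. Gromov,
\emph{Convex symplectic manifolds}, Proc. Sympos. Pure Math. \textbf{52}, Part 2,
Amer. Math. Soc., 1991, 135--162.

\bibitem[FLP]{FLP} X. Fang, P. Littelmann and M. Pabiniak,
\emph{Simplices in Newton--Okounkov bodies and the Gromov width of coadjoint
orbits}, Bull. Lond. Math. Soc. \textbf{50} (2018); arXiv:1607.01163.

\bibitem[G]{G} M. Gromov,
\emph{Pseudo holomorphic curves in symplectic manifolds},
Invent. Math. \textbf{82} (1985), 307--347.

\bibitem[HL]{HL} B. Hoffman and J. Lane,
\emph{Stratified gradient Hamiltonian vector fields and collective integrable
systems}, arXiv:2008.13656.

\bibitem[KT]{KT} Y. Karshon and S. Tolman,
\emph{The Gromov width of complex Grassmannians},
Algebr. Geom. Topol. \textbf{5} (2005), 911--922.

\bibitem[Kn]{Kn} A. W. Knapp,
\emph{Lie groups beyond an introduction}, 2nd ed., Birkh\"auser, 2002.

\bibitem[L]{L} R. Lazarsfeld,
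\emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[MP]{MP} D. McDuff and L. Polterovich,
\emph{Symplectic packings and algebraic geometry},
Invent. Math. \textbf{115} (1994).

\bibitem[Mo]{Mo} J. Moser,
\emph{On the volume elements on a manifold},
Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem[P1]{P1} M. Pabiniak,
\emph{Lower bounds for Gromov width in the special orthogonal coadjoint orbits},
arXiv:1201.0240.

\bibitem[P2]{P2} M. Pabiniak,
\emph{Gromov width of non-regular coadjoint orbits of $U(n)$, $SO(2n)$ and
$SO(2n+1)$}, Math. Res. Lett. \textbf{21} (2014), 187--205.

\bibitem[WN]{WN} D. Witt Nystr\"om,
\emph{Canonical growth conditions associated to ample line bundles},
Duke Math. J. \textbf{167} (2018); arXiv:1509.05528.

\end{thebibliography}

\end{document}
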